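\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Instability of blast waves]{Spectral instability of the Sedov--Taylor blast wave for adiabatic index near one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adapting the strong-layer analysis of Costanzino, Humpherys, Nguyen, and Zumbrun, we study stability of the self-similar point explosion of Sedov, Taylor, and von Neumann by a combination of asymptotic ODE estimates and energy estimates. We prove that the blast wave is spectrally unstable when the adiabatic index $\gamma$ is close to $1$, as predicted by Vishniac in 1983 from a thin-shell model. In three dimensions, every spherical harmonic of degree $9\le \ell\le c/(\gamma-1)$ carries an oscillatory mode of finite energy whose growth exponent is of order $\ell^{1/2}$. For fixed $\ell\geq 1$ and $\gamma$ near $1$ we find the whole nonstable point spectrum: it is empty for $\ell\le 8$ and is one conjugate pair for $\ell\ge 9$. The condition at the singular center of the wave is derived from finiteness of energy, and the instability is excited by smooth data supported away from the center. No numerical computation is used.
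\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the compressible Euler equations
\begin{equation}\label{euler}
\begin{aligned}
\rho_t+\dv(\rho u)&=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p&=0,\\
(\rho E)_t+\dv((\rho E+p)u)&=0
\end{aligned}
\end{equation}
on $\mathbb R^d$, $d\ge2$, with polytropic pressure
\[
p=(\gamma-1)\rho(E-|u|^2/2),\qquad \gamma>1.
\]
Energy released at a point in a cold uniform gas, $(\rho,u,p)=(1,0,0)$, drives the self-similar \emph{blast wave} of Sedov, Taylor, and von Neumann \cite{Se,Ta,vN}. In suitable units it is bounded by a spherical shock of radius
\begin{equation}\label{R}
R(t)=t^{1/\beta},\qquad \beta:=1+d/2,
\end{equation}
which compresses the gas by the factor $1/\eps$, where
\[
\eps:=\frac{\gamma-1}{\gamma+1}.
\]
This solution is the standard description of strong explosions and of supernova remnants in their adiabatic stage.

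Its use in that role presupposes that it is \emph{stable}, so that deformations of the front become small compared with $R(t)$. Bernstein and Book \cite{BB} found stability in the exceptional case of a power-law profile ($\gamma=7$ when $d=3$), for which the linearized equations can be solved exactly. On the other hand, Vishniac \cite{V} argued from a thin-shell model that a strongly compressive, decelerating shock should develop growing oscillations. Ryu and Vishniac \cite{RV} integrated the linearized equations numerically and found such modes for $\gamma$ below about $1.2$. The effect has been studied by further asymptotics \cite{VR,SBMM}, by simulation \cite{MN}, and by experiment \cite{G}.

To our knowledge, however, \emph{instability has not been proved for any value of $\gamma$}. Even the formulation has been debated, since the density vanishes and the temperature is infinite at the center, and the computed modes diverge there. Kushnir, Waxman, and Shvarts \cite{KWS} proposed for this reason a different treatment of the center, and obtained different growth rates at small wave number and small $\gamma$.

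In this paper we prove instability for all $\gamma$ sufficiently near $1$. The method comes from the study of Navier--Stokes boundary layers by Costanzino, Humpherys, Nguyen, and Zumbrun \cite{CHNZ}, itself based on \cite{HLZ}. One passes to Lagrangian coordinates, rescales so that the coefficients stay bounded under infinite compression, and confines the nonstable spectrum by an energy estimate independent of the compression. One then shows that the Evans function converges to that of a pressureless limit, although the effects of pressure persist near spatial infinity. For the blast wave, the gas behind the shock takes the place of the boundary layer, and the hot center takes the place of spatial infinity.

Our conclusions for $d=3$ are as follows. If $\gamma-1$ is small, then for each degree $9\le\ell\le c/(\gamma-1)$ there is a finite-energy solution of the linearized equations with shock surface $|x|=R(t)(1+t^sY_\ell)$, $Y_\ell$ a spherical harmonic, where
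\begin{equation}\label{s3}
s=\frac{-11+\sqrt{37+12i\sqrt{4\ell(\ell+1)-9}}}{10}+O\big((\gamma-1)\ell^{3/2}\big),\qquad \re s>0 .
\end{equation}
In particular, there are growth exponents of order $(\gamma-1)^{-1/2}$. For fixed $\ell\ge1$ and $\gamma$ near $1$ there are no nonstable modes besides these and their conjugates. Precise statements, for all $d\ge2$, are in Section \ref{main}.

\subsection{Discussion and open problems}
The mechanism of instability is due to Vishniac. Dispersion relations of the type \eqref{s3}, and the scale of the largest growth rate, were obtained formally in \cite{V,RV,VR,SBMM}, and we claim no priority for them. What is added here is a proof for the full linearized Euler equations, with an error bound uniform over a band of harmonics of width $(\gamma-1)^{-1}$, and with a complete count in each fixed harmonic.

We also clarify the role of the center. Square integrability of the displacement and velocity with respect to mass turns out to force the condition used in \cite{RV}, that the pressure perturbation vanish at the center. The displacement of such a mode need not be bounded there. Theorem \ref{data} shows that the growth is nevertheless not an artifact of singular data.

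There are two differences from \cite{CHNZ}. The unstable roots occur in conjugate pairs, so a mod-two stability index cannot detect them. In compensation, the limiting Evans function is rational, and its zeros can be written down.

Our results are linear, and we do not give a numerical value for the admissible range of $\gamma$. It remains open to prove the threshold $\gamma\approx1.2$, to prove stability for $\gamma=7/5$ and $5/3$, and to treat $\ell\gg(\gamma-1)^{-1}$. Radial perturbations, for which a different condition at the center is needed, are not considered. Nonlinear instability appears to require a new idea for the core, where linearization is not uniformly valid.

\section{Preliminaries}

Below, $\eps$ is assumed small depending on $d$. Constants $c,C>0$ depend only on $d$ unless stated otherwise.

\subsection{Lagrangian formulation}
Label particles by their initial position $a\in\mathbb R^d$, so that $da$ is the mass measure. Let $X(t,a)$ be the position and $J=\det\nabla_aX=1/\rho$. Suppose that the shock reaches $a$ at time $t_*(a)$, with speed $V=1/|\nabla t_*|$ and normal $n=V\nabla t_*$. For $t>t_*(a)$, equations \eqref{euler} become
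\begin{equation}\label{lag}
(\nabla_aX)^TX_{tt}=-J\nabla_ap,\qquad pJ^\gamma=(1-\eps)\eps^\gamma V(a)^2,
\end{equation}
with
\begin{equation}\label{RH}
X=a,\qquad X_t=(1-\eps)Vn\qquad\text{at }t=t_*(a).
\end{equation}
Differentiating the first condition gives $\nabla_aX=I-(1-\eps)n\otimes n$ at the shock. Hence $J=\eps$ and $p=(1-\eps)V^2$ there, which are the remaining Rankine--Hugoniot conditions.

\subsection{Rescaled coordinates}
With $R$ as in \eqref{R}, set
\[
\tau=\log R,\qquad \sigma=\log(R/|a|),\qquad \omega=a/|a|.
\]
The unperturbed shock is at $\sigma=0$ and the center is at $\sigma=+\infty$. At fixed $a$,
\begin{equation}\label{dt}
\partial_t=\frac{\dot R}{R}(\partial_\tau+\partial_\sigma),\qquad
\partial_t^2=\Big(\frac{\dot R}{R}\Big)^2(\partial_\tau+\partial_\sigma)(\partial_\tau+\partial_\sigma-\beta).
\end{equation}
A prime will denote $\partial_\sigma$.

\subsection{Blast-wave profiles}
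Write the blast wave as $\hat X=r\omega$, $r=R\chi(\sigma)$, $\hat p=\dot R^2P(\sigma)$, and put
\begin{equation}\label{defs}
\theta=-\frac{\chi'}{\chi},\qquad w=e^{-d\sigma}\chi^{2-d},\qquad \mu=\frac wP,\qquad
A=-(1-\theta)\Big(\frac d2+\theta\Big)-\theta'.
\end{equation}
Then $r\partial_r=-\theta^{-1}\partial_\sigma$ at fixed time, and
\begin{equation}\label{basic}
\hat J=e^{d\sigma}\chi^d\theta,\qquad
\hat X_{tt}=\Big(\frac{\dot R}{R}\Big)^2rA\,\omega,\qquad
\hat J\hat p=\Big(\frac{\dot R}{R}\Big)^2r^2\frac\theta\mu .
\end{equation}
Since $V^2=\dot R^2e^{d\sigma}$, equations \eqref{lag}--\eqref{RH} reduce to
\begin{equation}\label{prof}
\frac{P'}P=\mu A=-d(\gamma-1)+d\gamma\theta-\gamma\frac{\theta'}\theta,\qquad
(\chi,\theta,P)(0)=(1,\eps,1-\eps).
\end{equation}
The blast wave also satisfies Sedov's energy integral (\cite{Se}; see \cite[\S106]{LL} for $d=3$). This states that the energy inside each sphere $\sigma=\text{constant}$ is independent of time, and in our variables it reads
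\begin{equation}\label{sedov}
\mu=\frac{2(1-\theta/\theta_*)}{(1-\theta)^2},\qquad \theta_*:=\frac{\gamma-1}\gamma=\frac{2\eps}{1+\eps}.
\end{equation}

\begin{lemma}\label{profile}
On $0\le\sigma<\infty$,
\[
\eps\le\theta<2\eps,\qquad 0<\mu\le2,\qquad 0<\theta'\le C\eps\mu,\qquad
|\theta''|+|A+d/2|+|A'|\le C\eps .
\]
Moreover, $P$ decreases to a positive limit.
\end{lemma}

\begin{proof}
Eliminating $A$ from \eqref{prof} and using \eqref{sedov}, we get the scalar equation
\[
\theta'=\theta\mu\,\frac{(1-\theta)\big[\frac d2+\theta-\frac d2(\gamma-1)(1-\theta)\big]}{\gamma-\theta\mu}.
\]
On $[\eps,\theta_*]$ we have $0\le\mu\le2$, and the fraction equals $d/2+O(\eps)$. The right side thus vanishes only at $\theta_*$, and $\theta$ increases from $\eps$ to $\theta_*$. Since $d\mu/d\theta=O(1/\eps)$, we have $\mu'=O(1)$ and $\theta''=O(\eps)$, which gives the bounds on $A$. Finally $P'/P=\mu A<0$, and $\int\mu\le C\int\theta'/\theta\le C$.
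\end{proof}

\subsection{Eigenvalue equations}
Let $Y(\omega)$ be a spherical harmonic of degree $\ell\ge1$, so that
\[
-\Delta_\omega Y=\Lambda Y,\qquad\Lambda:=\ell(\ell+d-2).
\]
We perturb the shock to $|x|=R(1+zR^\lambda Y)$, and we perturb $X$ and $p$, at fixed $a$, by
\begin{equation}\label{ansatz}
\xi=R^\lambda r\big(f(\sigma)Y\omega+g(\sigma)\nabla_\omega Y\big),\qquad
\delta p=R^\lambda\hat p\,\Pi(\sigma)Y.
\end{equation}
Relative to the blast wave, these grow like $t^s$ with $s=\lambda/\beta$. With derivatives taken in the unperturbed position $x=\hat X$, the linearization of \eqref{lag} is
\begin{equation}\label{lin}
\xi_{tt}+(\nabla\xi)^T\hat X_{tt}-(\dv\xi)\hat X_{tt}=-\hat J\nabla\delta p,\qquad
\frac{\delta p}{\hat p}=-\gamma\dv\xi+2\frac{\delta V}V,
\end{equation}
where $((\nabla\xi)^Tv)_i=\sum_jv_j\partial_i\xi_j$. To first order, the perturbed shock reaches $a$ when $\tau=\log|a|-z|a|^\lambda Y$. Since $\dot R$ is proportional to $R^{-d/2}$, it does so with
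\begin{equation}\label{dV}
\delta V/V=(\lambda+\beta)z|a|^\lambda Y,\qquad n=\omega-z|a|^\lambda\nabla_\omega Y .
\end{equation}

Introduce
\[
\T:=\partial_\sigma+\lambda+1-\theta,\qquad
\Div(f,g):=d\,f-\frac{f'}\theta-\Lambda g,\qquad
S:=2(\lambda+\beta)ze^{-\lambda\sigma}.
\]
By \eqref{dt}, $\partial_t$ acts on $\bx:=(f,g)$ in \eqref{ansatz} as $(\dot R/R)\T$. Also,
\[
\dv\xi=R^\lambda Y\Div\bx,\qquad
(\nabla\xi)^T\omega=R^\lambda\big((f-f'/\theta)Y\omega+(f-g)\nabla_\omega Y\big).
\]
Substituting in \eqref{lin} and using \eqref{basic}, we obtain
\begin{subequations}\label{eig}
\begin{align}
\gamma\Div\bx&=S-\Pi,\label{eig1}\\
\T(\T-\beta)f&=(P\Pi)'/w+A\big((d-1)f-\Lambda g\big),\label{eig2}\\
\T(\T-\beta)g&=-\theta\Pi/\mu+A(g-f).\label{eig3}
\end{align}
\end{subequations}
Linearizing \eqref{RH} with the help of \eqref{dV} gives, at $\sigma=0$,
\begin{equation}\label{bc}
f=(1-\eps)z,\quad g=0,\quad \T f=\big((1-\eps)(\lambda+\beta)+A\big)z,\quad \T g=-(1-\eps)z .
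\end{equation}
By \eqref{defs}, \eqref{prof}, and \eqref{eig1}, it follows that
\begin{equation}\label{bc2}
f'(0)=-\theta'(0)z,\qquad \Pi(0)=\big(2\lambda+2+(\mu A)(0)\big)z .
\end{equation}
A divergence-free tangential part of $\xi$ would solve a homogeneous ODE with zero data at the shock, so nothing is lost by omitting it from \eqref{ansatz}.

Set $W=\chi^2e^{-d\sigma}$ and $H=\chi^dP\theta=W\theta/\mu$, and define
\[
\|\bx\|^2=\int_0^\infty W(|f|^2+\Lambda|g|^2)\,d\sigma,\qquad
\cP=\frac1\gamma\int_0^\infty H|\Pi|^2\,d\sigma .
\]
Up to factors depending only on time, $\|\bx\|^2$, $\|\T\bx\|^2$, and $\cP$ are $\int|\xi|^2da$, $\int|\xi_t|^2da$, and the acoustic energy $\int|\delta p|^2/(\gamma\hat p)\,dx$.

We say that a solution has \emph{finite energy} if $\|\bx\|+\|\T\bx\|<\infty$. We call $\lambda$ an \emph{eigenvalue in harmonic $\ell$} if \eqref{eig}--\eqref{bc} has a finite-energy solution with $z\ne0$. Nothing else is imposed at the center.

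\begin{remark}
As a check on \eqref{eig}--\eqref{bc}, translation of the blast wave in space gives the solution $\ell=1$, $\lambda=-1$, $z=1$, $f=\chi^{-1}-\theta e^\sigma$, $g=\chi^{-1}-e^\sigma$, $\Pi=\mu Ae^\sigma$.
\end{remark}

\subsection{Preliminary estimates}
The following bound, which is uniform in the compression ratio, is proved in Appendix \ref{app}.

\begin{proposition}\label{hf}
For each $\ell\ge1$ there are $\eps_\ell,K_\ell>0$ such that, for $\eps\le\eps_\ell$, all eigenvalues in harmonic $\ell$ with $\re\lambda\ge0$ satisfy $|\lambda|\le K_\ell$.
\end{proposition}

\subsection{Evans function formulation}\label{evans}
The coefficient $\theta/\mu$ in \eqref{eig3} is $O(\eps)$ for bounded $\sigma$ but grows exponentially as $\sigma\to\infty$. Tangential pressure forces are therefore not negligible in the core, however small $\eps$ may be. We remove this growth, and also the term $f''$ in \eqref{eig2}, by setting
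\[
k:=g'+\lambda g,\qquad q:=\Pi/\mu-f'.
\]
We have $P\Pi=w(q+f')$, $w'/w=-d+(d-2)\theta$, and
\[
\T(\T-\beta)=\partial_\sigma^2+\big(2\lambda+1-\tfrac d2-2\theta\big)\partial_\sigma+\lambda^2+\big(1-\tfrac d2-2\theta\big)\lambda+A .
\]
Thus \eqref{eig} is equivalent to the following system for $U=(f,g,k,q)$, with $F=0$:
\begin{equation}\label{sys}
\begin{aligned}
f'&=\frac{\theta}{1-\theta\mu/\gamma}\Big(d\,f-\Lambda g+\frac{\mu q-S}\gamma\Big),\\
g'&=-\lambda g+k,\\
k'&=-\big(\lambda+1-\tfrac d2-2\theta\big)k-Af-\theta(q+f'),\\
q'&=\big(d-(d-2)\theta\big)q+(2\lambda+\beta-d\theta)f'\\
&\qquad+\big(\lambda^2+(1-\tfrac d2-2\theta)\lambda-(d-2)A\big)f+A\Lambda g-F.
\end{aligned}
\end{equation}
All coefficients are now bounded in $\sigma$. The forcing $F\in C_c^\infty(0,\infty)$ is included for later use. Since $\mu(0)=1/(1-\eps)$, conditions \eqref{bc}--\eqref{bc2} become
\begin{gather}
(f,g,k)(0)=(1-\eps)z\,(1,0,-1),\label{bca}\\
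q(0)=q_*z,\qquad q_*:=(1-\eps)\big(2\lambda+2-\tfrac d2-\eps\big).\label{bcb}
\end{gather}
Conversely, \eqref{bca}--\eqref{bcb} imply \eqref{bc}, because the first line of \eqref{sys} determines $f'(0)$ from $U(0)$ and $z$. In particular, $z=0$ gives only the zero solution when $F=0$.

For $\re\lambda\ge0$ let
\begin{equation}\label{N}
N=N(\lambda,\ell):=(1+|\lambda|)^2+\frac{\Lambda}{(1+\re\lambda)^2}.
\end{equation}
We show in Section \ref{singular} that, if $\eps N$ is small, then \eqref{sys}, \eqref{bca} has exactly one finite-energy solution. Taking this solution with $z=1$ and $F=0$, we define the \emph{Evans function} to be the defect in the remaining boundary condition,
\begin{equation}\label{D}
D(\lambda):=q_*-q(0).
\end{equation}

\section{Main results}\label{main}

\subsection{The thin-shell limit}\label{limit}
Setting $\eps=\theta=0$ and $A=-d/2$ in \eqref{sys}, we obtain the \emph{limiting system}
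\begin{equation}\label{sys0}
\begin{aligned}
f'&=0,\qquad g'+\lambda g=k,\qquad k'+\big(\lambda+1-\tfrac d2\big)k=\tfrac d2f,\\
q'-d\,q&=m(\lambda)f-\tfrac d2\Lambda g-F,
\end{aligned}
\end{equation}
where $m(\lambda)=\lambda^2+(1-\frac d2)\lambda+\frac12d(d-2)$. The gas now lies in a shell of zero thickness, along which it slides with no tangential pressure force.

Take $F=0$ and $(f,g,k)(0)=(1,0,-1)$. Then $f\equiv1$, and integration against $e^{-d\sigma}$ gives
\[
\int_0^\infty e^{-d\sigma}k=-\frac1{2(\lambda+\beta)},\qquad
\int_0^\infty e^{-d\sigma}g=-\frac1{2(\lambda+\beta)(\lambda+d)} .
\]
The solution with $q=o(e^{d\sigma})$ has $q(0)=-\int_0^\infty e^{-d\sigma}(m-\frac d2\Lambda g)$. The \emph{limiting Evans function} $D^0:=2\lambda+2-\frac d2-q(0)$ is therefore
\begin{equation}\label{D0}
D^0(\lambda)=\frac1d\Big(\lambda^2+b\lambda+d+\frac{d^2\Lambda}{4(\lambda+d)(\lambda+\beta)}\Big),\qquad b:=d+\beta .
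\end{equation}
We shall need the number
\[
\Lambda_*:=\frac{d^2}4+\frac{(d+4)b^2}{d}
\]
and, for $\Lambda>d^2/4$, the root of $D^0$ given by the principal square root in
\begin{equation}\label{root}
\lambda_\ell:=-\frac b2+\Big(\frac{b^2-d(d+4)}4+\frac{id}2\sqrt{\Lambda-d^2/4}\Big)^{1/2}.
\end{equation}

\subsection{Analytical results}

\begin{theorem}[Convergence]\label{conv}
There is $c_0>0$ with the following property. If $\ell\ge1$, $\re\lambda\ge0$, and $\eps N\le c_0$, then $D$ is defined and analytic near $\lambda$, vanishes at $\lambda$ if and only if $\lambda$ is an eigenvalue in harmonic $\ell$, and satisfies
\begin{equation}\label{err}
|D(\lambda)-D^0(\lambda)|\le C\eps N^2 .
\end{equation}
\end{theorem}

\begin{theorem}[Instability]\label{inst}
There is $c_1>0$ such that, whenever $\Lambda>\Lambda_*$ and $\eps\ell\le c_1$, harmonic $\ell$ has a pair of nonreal eigenvalues $\lambda_{\ell,\eps}$, $\bar\lambda_{\ell,\eps}$. They are simple zeros of $D$, and
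\[
|\lambda_{\ell,\eps}-\lambda_\ell|\le C\eps\ell^{3/2},\qquad \re\lambda_{\ell,\eps}\ge c\,\ell^{1/2}.
\]
The corresponding modes have finite acoustic energy, and their pressure perturbation tends to zero at the center.
\end{theorem}

\begin{theorem}[Count]\label{count}
Fix $\ell\ge1$ with $\Lambda\ne\Lambda_*$, and let $\eps$ be sufficiently small depending on $\ell$. If $\Lambda<\Lambda_*$, harmonic $\ell$ has no eigenvalue with $\re\lambda\ge0$. If $\Lambda>\Lambda_*$, its only such eigenvalues are $\lambda_{\ell,\eps}$ and $\bar\lambda_{\ell,\eps}$.
\end{theorem}

The time-dependent linearized problem in harmonic $\ell$ is \eqref{eig}--\eqref{bc} with $\lambda$ replaced by $\partial_\tau$, and with $S$ determined by
\[
(\partial_\tau+\partial_\sigma)S=0,\qquad S|_{\sigma=0}=2(\partial_\tau+\beta)z .
\]
We consider as data a smooth radial impulse supported away from the shock and the center:
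\begin{equation}\label{kick}
z=0,\qquad \bx=0,\qquad S=0,\qquad \partial_\tau\bx=(F,0)\qquad\text{at }\tau=0 .
\end{equation}

\begin{theorem}[Smooth data]\label{data}
Let $F\in C_c^\infty(0,\infty)$ with $\int e^{-d\sigma}F\ne0$. There is $c_F\in(0,c_1]$ such that, if $\Lambda>\Lambda_*$, $\eps\ell\le c_F$, and $\nu<\re\lambda_{\ell,\eps}$, then no smooth solution on $\tau,\sigma\ge0$ with data \eqref{kick} satisfies
\begin{equation}\label{slow}
|z|+|\partial_\tau z|+\|\bx\|+\|\T\bx\|+\cP^{1/2}=O(e^{\nu\tau}).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
In each dimension $d\ge2$ there is $\gamma_d>1$ such that the blast wave is spectrally unstable for $1<\gamma<\gamma_d$. It then has finite-energy modes growing like $t^s$ relative to the wave, with $\re s\ge c(\gamma-1)^{-1/2}$.
\end{corollary}

\subsection{Conclusions}
For $d=3$ we have $\Lambda_*=437/6$, which lies between $8\cdot9$ and $9\cdot10$. The unstable harmonics thus begin at $\ell=9$, and \eqref{s3} is Theorem \ref{inst} with $s=2\lambda/5$. For $d=2$ we have $\Lambda_*=49$. The harmonics $1\le\ell\le6$ are then stable and those with $\ell\ge8$ unstable, in the sense of Theorem \ref{count}. The harmonic $\ell=7$ is neutral in the limit, and we do not decide it.

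\section{Analysis of the singular region}\label{singular}

The coefficients of \eqref{sys} differ from those of \eqref{sys0} by terms that are small but do not decay as $\sigma\to\infty$. We therefore cannot expect solutions to converge uniformly down to the center. What survives is the gap between the growth rate $d$ of the pressure mode and the rates $0$, $-\lambda$, $-\lambda+d/2-1$ of the other modes of \eqref{sys0}. Finite energy corresponds to a rate near $d/2$, which lies in this gap.

Accordingly, let $L^1_\kappa$ be the space with norm $|h|_\kappa=\int_0^\infty e^{-\kappa\sigma}|h|\,d\sigma$, and put
\[
\kappa_0=(d-1)/2,\qquad \kappa_1=(d+1)/2<d .
\]
We write $L^2_W$ for $L^2(W\,d\sigma)$. Since $e^{-(d+4\eps)\sigma}\le W\le e^{-d\sigma}$, we have $L^2_W\subset L^1_{\kappa_1}$.

\subsection{The condition at the center}

\begin{lemma}\label{center}
Let $\ell\ge1$, $\re\lambda\ge0$, and let $U$ solve \eqref{sys}.

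\textup{(i)} If $U$ has finite energy, then $U\in L^2_W$, and so $U\in L^1_{\kappa_1}$.

\textup{(ii)} If $U\in L^1_{\kappa_0}$, then $U$ has finite energy, $\cP<\infty$, and $\Pi\to0$ as $\sigma\to\infty$.
\end{lemma}

\begin{proof}
(i) By hypothesis $f,f',g,k\in L^2_W$. The last line of \eqref{sys} thus reads $(wq)'=wh$ with $h\in L^2_W$, and so
\[
q=\frac{\alpha}{w}+q_1,\qquad q_1(\sigma)=-\int_\sigma^\infty\frac{w(y)}{w(\sigma)}h(y)\,dy,
\]
for a constant $\alpha$. The logarithmic derivative of $wW^{-1/2}$ is $-d/2+(d-1)\theta\le-d/4$. Hence $q_1\in L^2_W$ by Young's convolution inequality.

The third line of \eqref{sys} now gives $k'+\alpha\theta/w\in L^1_{\kappa_1}$, so that
\[
k(\sigma)=-\alpha\int_0^\sigma\frac\theta w+O(e^{\kappa_1\sigma}).
\]
We have $\theta/w\ge\eps e^{(d-2d\eps)\sigma}$, and $d-2d\eps>\kappa_1$. As $k\in L^1_{\kappa_1}$, this forces $\alpha=0$.

(ii) By \eqref{sys}, $U'\in L^1_{\kappa_0}$, so $U=O(e^{\kappa_0\sigma})$, and then also $U'=O(e^{\kappa_0\sigma})$. Since $2\kappa_0<d$, the energy and $\gamma\cP=\int W\theta\mu|q+f'|^2$ are finite. Finally, $P$ is bounded below, so $\Pi=(w/P)(q+f')\to0$.
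\end{proof}

\subsection{Comparison with the limiting system}

\begin{proposition}\label{fix}
There is $c_0>0$ such that the following holds for $\ell\ge1$, $\re\lambda\ge0$, $\eps N\le c_0$, and $\kappa\in\{\kappa_0,\kappa_1\}$. Given $z$ and $F$, problem \eqref{sys}, \eqref{bca} has a unique solution $U\in L^1_\kappa$. It is linear in $(z,F)$ and analytic near $\lambda$. If $U^0\in L^1_\kappa$ solves \eqref{sys0} with $(f^0,g^0,k^0)(0)=z(1,0,-1)$, then
\begin{equation}\label{comp}
|q(0)-q^0(0)|\le C\eps N\big(N|z|+|F|_\kappa\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\varrho=1+\re\lambda$, and give $(L^1_\kappa)^4$ the norm
\[
[U]:=|f|_\kappa+\varrho|k|_\kappa+\varrho^2|g|_\kappa+N^{-1}|q|_\kappa .
\]
Consider first \eqref{sys0} with $g(0)=0$ and with sources $h_1,h_2,h_3$ added to the equations for $f,k,q$.

If $y'+\alpha y=h$ with $\kappa+\re\alpha>0$, then
\[
|y|_\kappa\le\frac{|y(0)|+|h|_\kappa}{\kappa+\re\alpha}.
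\]
For the equations of $f$, $k$, and $g$, the denominator is at least $1/2$, $\varrho/2$, and $\varrho/2$, respectively. The equation $q'-d\,q=h$ has the unique solution $q(\sigma)=-\int_\sigma^\infty e^{d(\sigma-y)}h(y)\,dy$ in $L^1_\kappa$, and $|q|_\kappa+|q(0)|\le3|h|_\kappa$. We solve for $f,k,g,q$ in this order, and use $|m(\lambda)|+\Lambda\varrho^{-2}\le CN$. This gives
\begin{equation}\label{linest}
[U]+\frac{|q(0)|}N\le C\Big(|f(0)|+|k(0)|+|h_1|_\kappa+|h_2|_\kappa+\frac{|h_3|_\kappa+|F|_\kappa}N\Big).
\end{equation}

System \eqref{sys} has this form. With $A_1:=A+d/2$, the sources are
\begin{align*}
h_1&=\frac{\theta}{1-\theta\mu/\gamma}\Big(d\,f-\Lambda g+\frac{\mu q-S}\gamma\Big),\\
h_2&=2\theta k-A_1f-\theta(q+h_1),\\
h_3&=-(d-2)\theta q+(2\lambda+\beta-d\theta)h_1-\big(2\theta\lambda+(d-2)A_1\big)f+A_1\Lambda g .
\end{align*}
By Lemma \ref{profile}, $\theta$ and $A_1$ are $O(\eps)$ and $\mu\le2$, uniformly in $\sigma$. Moreover,
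\[
\Lambda|g|_\kappa+|q|_\kappa\le N[U],\qquad |S|_\kappa\le CN|z|,\qquad 1+|\lambda|\le N .
\]
It follows that
\begin{equation}\label{rem}
|h_1|_\kappa+|h_2|_\kappa+N^{-1}|h_3|_\kappa\le C\eps N([U]+|z|).
\end{equation}

By \eqref{linest} and \eqref{rem}, problem \eqref{sys}, \eqref{bca} is an affine fixed-point equation whose linear part has norm at most $C\eps N$. Choose $c_0$ so that this is at most $1/2$. There is then a unique solution, and
\[
[U]\le C\big(|z|+|F|_\kappa/N\big).
\]
The operators involved, and $S$, are analytic in $\lambda$ for $\re\lambda>-1/2$. The Neumann series therefore shows that $U$ and $q(0)$ are analytic near $\lambda$.

Finally, $U-U^0$ solves the limiting system with sources $h_j$, without $F$, and with initial values of $f,k$ of size $\eps|z|$. Applying \eqref{linest} and \eqref{rem} to it gives \eqref{comp}.
\end{proof}

Since $L^1_{\kappa_0}\subset L^1_{\kappa_1}$, the solutions obtained for the two weights coincide. By Lemma \ref{center}, this solution is the unique one of finite energy, as claimed in Section \ref{evans}.

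\section{Proof of the main theorems}

\subsection{Convergence to $D^0$}

\begin{proof}[Proof of Theorem \ref{conv}]
By definition, $\lambda$ is an eigenvalue if and only if the finite-energy solution of \eqref{sys}, \eqref{bca} with $z=1$, $F=0$ also satisfies \eqref{bcb}. This says that $D(\lambda)=0$. Analyticity follows from Proposition \ref{fix}. The bound \eqref{err} follows from \eqref{comp}, the computation in Section \ref{limit}, and $|q_*-(2\lambda+2-d/2)|\le C\eps N$.
\end{proof}

\subsection{Zeros of $D^0$}

\begin{lemma}\label{roots}
On $\re\lambda\ge0$, the function $D^0$ has no zeros if $\Lambda<\Lambda_*$. If $\Lambda>\Lambda_*$, it has exactly the two simple zeros $\lambda_\ell$, $\bar\lambda_\ell$, and
\begin{equation}\label{size}
c\,\ell^{1/2}\le\re\lambda_\ell,\ \im\lambda_\ell\le C\ell^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $y=\lambda^2+b\lambda$ and $y_0=d(d+4)/4$. Then $(\lambda+d)(\lambda+\beta)=y+d\beta$, and
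\begin{equation}\label{quartic}
d(\lambda+d)(\lambda+\beta)D^0(\lambda)=(y+y_0)^2+\frac{d^2}4\Big(\Lambda-\frac{d^2}4\Big).
\end{equation}
If $\Lambda\le d^2/4$, the roots in $y$ are real and at most $-y_0+d^2/4=-d$. All four roots in $\lambda$ then have negative real part.

If $\Lambda>d^2/4$, then $y=-y_0\pm iy_1$ with $y_1=\frac d2\sqrt{\Lambda-d^2/4}$. The four roots are $\lambda_\ell$, $\bar\lambda_\ell$, $-b-\lambda_\ell$, and $-b-\bar\lambda_\ell$, and the last two have real part less than $-b/2$. Write $\lambda_\ell=\eta+i\zeta$, where $\eta>-b/2$ and $\zeta>0$. Then $\zeta^2=y_0+\eta(\eta+b)$ and $y_1=(2\eta+b)\zeta$, so
\[
y_1^2=(2\eta+b)^2\big(y_0+\eta(\eta+b)\big).
\]
Thus $\eta$ has the sign of $y_1^2-b^2y_0$, which is the sign of $\Lambda-\Lambda_*$. Finally, $\lambda_\ell=e^{i\pi/4}(d\ell/2)^{1/2}+O(1)$ as $\ell\to\infty$. This gives \eqref{size}, since $\ell$ ranges over integers with $\Lambda>\Lambda_*$.
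\end{proof}

\subsection{Instability}

\begin{proof}[Proof of Theorem \ref{inst}]
By \eqref{size}, we may fix $c_2>0$, independent of $\ell$, so that on the disc $|\lambda-\lambda_\ell|\le c_2\ell^{1/2}$ both $\re\lambda$ and $\im\lambda$ are comparable to $\ell^{1/2}$. On this disc $N\le C\ell$, so Theorem \ref{conv} applies when $\eps\ell$ is small, and
\[
|D-D^0|\le C_1\eps\ell^2 .
\]
The other three roots of \eqref{quartic} are at distance at least $c\ell^{1/2}$ from the disc, while $|\lambda+d||\lambda+\beta|\le C\ell$ on it. Hence
\[
|D^0(\lambda)|\ge c_3\ell^{1/2}|\lambda-\lambda_\ell| .
\]
For $c_1$ small, the circle of radius $2(C_1/c_3)\eps\ell^{3/2}$ about $\lambda_\ell$ lies in the disc, and on it $|D-D^0|<|D^0|$. By Rouch\'e's theorem, $D$ has exactly one zero inside, and it is simple. Its conjugate is also a simple zero, since $D(\bar\lambda)=\overline{D(\lambda)}$. The assertions about the modes follow from Lemma \ref{center}(ii).
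\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\ell=\lfloor c_1/\eps\rfloor$ in Theorem \ref{inst}, and recall that $s=\lambda/\beta$.
\end{proof}

\subsection{Counting the nonstable eigenvalues}

\begin{proof}[Proof of Theorem \ref{count}]
Choose $K>K_\ell$ larger than the modulus of every zero of $D^0$. By Proposition \ref{hf}, all eigenvalues with $\re\lambda\ge0$ lie in the half-disc $\{\re\lambda\ge0,\ |\lambda|\le K\}$. On this set $N$ is bounded, so by Theorem \ref{conv} the eigenvalues are the zeros of $D$, and $D\to D^0$ uniformly as $\eps\to0$. By Lemma \ref{roots}, $D^0$ does not vanish on the boundary of the half-disc. For small $\eps$, therefore, $D$ does not vanish there either, and it has as many zeros inside as $D^0$. This number is $0$ if $\Lambda<\Lambda_*$ and $2$ if $\Lambda>\Lambda_*$.
\end{proof}

\subsection{Growth from smooth data}

\begin{proof}[Proof of Theorem \ref{data}]
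Suppose that \eqref{slow} holds, where we may assume $\nu>0$. Let $\lambda=\lambda_{\ell,\eps}$, and take the Laplace transform in $\tau$ at $\lambda$. The transforms of $z$, $\bx$, $\T\bx$, and $\Pi$ converge in the norms of \eqref{slow}. By \eqref{eig1}, so do those of $f'$ and $q$, in $L^2$ of bounded $\sigma$-intervals.

The only nonzero initial term comes from $\partial_\tau^2f$ in \eqref{eig2}, and it produces the term $-F$ in \eqref{sys}. Thus the transforms $(\tilde z,\tilde U)$ form a finite-energy solution of \eqref{sys}--\eqref{bcb}. To justify the boundary conditions, insert a cutoff in $\tau$ and let it recede. The truncated transforms solve \eqref{sys} up to errors tending to zero in $L^2(0,1)$, so they converge in $H^1(0,1)$.

By uniqueness, $\tilde U=\tilde zU_1+U_F$. Here $U_1$ and $U_F$ are the solutions of Proposition \ref{fix} with data $(1,0)$ and $(0,F)$. Condition \eqref{bcb} then gives
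\[
q_F(0)=D(\lambda)\tilde z=0 .
\]
For $z=0$, however, the limiting solution has $f^0=g^0=k^0=0$ and $q^0(0)=\int e^{-d\sigma}F$. Since $N\le C\ell$, estimate \eqref{comp} yields
\[
\Big|q_F(0)-\int_0^\infty e^{-d\sigma}F\Big|\le C\eps\ell\,|F|_{\kappa_0}.
\]
This is a contradiction if $c_F$ is small enough.
\end{proof}

\appendix
\section{Proof of the preliminary estimate}\label{app}

Here constants may depend on $\ell$. Let $\lambda$ be an eigenvalue with $\eta:=\re\lambda\ge0$ and $|\lambda|\ge1$, and normalize $z=1$. By Lemma \ref{center}(i) and \eqref{sys}, $U$ and its first two derivatives lie in $L^2_W$. All integrals below therefore converge, and there are no boundary terms at infinity.

Let $\langle\cdot,\cdot\rangle$ be the inner product associated with $\|\cdot\|$, and let $\by\cdot\bar\by_*=y_1\bar y_{*1}+\Lambda y_2\bar y_{*2}$ be its density. For scalar functions, $\|\cdot\|$ is the $L^2_W$ norm. Put
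\[
\bu=(u_1,u_2):=\T\bx,\qquad M\bx:=\big((d-1)f-\Lambda g,\ g-f\big).
\]
The matrix $M$ is symmetric for this inner product. Since $W'/W=-d-2\theta$,
\begin{equation}\label{parts}
\langle\T\by,\by_*\rangle+\langle\by,\T\by_*\rangle=2(\eta+\beta)\langle\by,\by_*\rangle-(\by\cdot\bar\by_*)(0).
\end{equation}
Pairing \eqref{eig2}--\eqref{eig3} with $\by$ and integrating the pressure term by parts, we get
\begin{equation}\label{weak}
\langle(\T-\beta)\bu,\by\rangle=-(P\Pi\bar y_1)(0)+\int H\Pi\,\overline{\Div\by}+\langle AM\bx,\by\rangle .
\end{equation}
From \eqref{bc}--\eqref{bc2},
\begin{equation}\label{traces}
\Pi(0)=2\lambda+O(1),\quad u_1(0)=(1-\eps)\lambda+O(1),\quad |u_2(0)|+|\bx(0)|=O(1).
\end{equation}
We also have $\int H\le\int\chi^d\theta=1/d$. Set $\mathcal E=\|\bu\|^2+\|\bx\|^2+\cP$, and let $\cR$ stand for any quantity bounded in modulus by
\[
C\big(\sqrt\eps+|\lambda|^{-1}\big)(1+\eta)\mathcal E+C|\lambda| .
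\]

\begin{lemma}\label{small}
We have $(1+\eta)\|f\|^2=\cR$. Also $\int H\varphi\Pi\bar S=\cR$, both for $\varphi=1$ and for $\varphi=1-\theta+\theta'/\theta$.
\end{lemma}

\begin{proof}
Since $W\theta^2=H\theta\mu\le C\eps H$, equation \eqref{eig1} gives
\[
\|f'\|\le C\eps(\|\bx\|+|\lambda|)+C\sqrt\eps\,\cP^{1/2}.
\]
From $\lambda f=u_1-f'-(1-\theta)f$ we then get $\|f\|^2\le C|\lambda|^{-2}\mathcal E+C\eps^2$. This proves the first claim.

For the second, take $\by=(\theta\varphi S/\lambda,0)$ in \eqref{weak}. We have $S'=-\lambda S$ and $|S/\lambda|\le C$, while $\theta\varphi$ and $(\theta\varphi)'$ are $O(\eps)$ by Lemma \ref{profile}. Hence, pointwise,
\[
\Div\by=\varphi S+O(1),\qquad |\by|+|\T\by|\le C\eps .
\]
Moving $\T$ from $\bu$ to $\by$ by \eqref{parts}, and using \eqref{traces}, we find
\[
\Big|\int H\varphi\Pi\bar S\Big|\le C\big(\cP^{1/2}+\eps(1+\eta)\|\bu\|+\eps\|\bx\|+\eps|\lambda|\big).
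\]
The right side is $\cR$ by Young's inequality and $1+\eta\le2|\lambda|$.
\end{proof}

\begin{lemma}\label{energy}
For $\eps$ small,
\[
\eta\|\bu\|^2+(\eta+\tfrac12)\cP+c(1+\eta)\|\bx\|^2+|\lambda|^2\le\cR .
\]
\end{lemma}

\begin{proof}
Take $\by=\bu$ in \eqref{weak} and take real parts. By \eqref{parts}, the left side is $\eta\|\bu\|^2-\frac12(\bu\cdot\bar\bu)(0)$.

For the pressure term, a direct computation with $\varphi=1-\theta+\theta'/\theta\ge1/2$ gives
\[
\Div\bu=(\lambda+\partial_\sigma+\varphi)\Div\bx-\frac{\theta'}\theta(M\bx)_1 .
\]
Here $\gamma\Div\bx=S-\Pi$ and $(\lambda+\partial_\sigma)S=0$. By \eqref{prof},
\[
H'/H=-(\gamma-1)\big(d(1-\theta)+\theta'/\theta\big)\le0,\qquad H(0)\le\eps .
\]
Also $H(\theta'/\theta)^2\le CH\mu^2\le C\eps W$, so the term containing $M\bx$ is at most $C\sqrt\eps\,\mathcal E$. Integrating $\re H\Pi\bar\Pi'$ by parts and using Lemma \ref{small}, we obtain
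\[
\re\int H\Pi\,\overline{\Div\bu}\le-(\eta+\tfrac12)\cP+\tfrac\eps2|\Pi(0)|^2+\cR .
\]

For the last term of \eqref{weak}, the symmetry of $M$, identity \eqref{parts}, and $A'=O(\eps)$ give
\[
\re\langle AM\bx,\bu\rangle=(\eta+\beta)\langle AM\bx,\bx\rangle+O(\eps\|\bx\|^2+1).
\]
We have $-d\le A\le-d/4$ and $M\bx\cdot\bar\bx\ge\frac12\Lambda|g|^2-2\Lambda|f|^2$. Thus $\langle AM\bx,\bx\rangle\le-c\|\bx\|^2+C\|f\|^2$, and by Lemma \ref{small},
\[
\re\langle AM\bx,\bu\rangle\le-c(1+\eta)\|\bx\|^2+\cR .
\]

It remains to collect the boundary terms on the left. By \eqref{traces} they equal
\[
\re(P\Pi\bar u_1)(0)-\tfrac12(\bu\cdot\bar\bu)(0)-\tfrac\eps2|\Pi(0)|^2
=\big(\tfrac32(1-\eps)^2-2\eps\big)|\lambda|^2+O(|\lambda|),
\]
which is at least $|\lambda|^2-C|\lambda|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hf}]
We claim that
\begin{equation}\label{final}
c(1+\eta)\mathcal E+|\lambda|^2\le\cR .
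\end{equation}
For $\eta\ge1$ this is Lemma \ref{energy}. For $\eta\le1$, take $\by=\b x$ to be the displacement $\bx$ in \eqref{weak}. By \eqref{parts}, \eqref{eig1}, and \eqref{traces},
\[
(2\eta+\beta)\langle\bu,\bx\rangle-\|\bu\|^2=-\cP+\frac1\gamma\int H\Pi\bar S+\langle AM\bx,\bx\rangle+O(|\lambda|).
\]
Lemma \ref{small} and Young's inequality then give $\|\bu\|^2\le C(\|\bx\|^2+\cP)+\cR$. Adding a small multiple of this to the inequality of Lemma \ref{energy} proves \eqref{final}.

If $\eps$ is small and $|\lambda|$ is large, both depending only on $d$ and $\ell$, then the part of $\cR$ containing $\mathcal E$ can be absorbed in the left side of \eqref{final}. What is left is $|\lambda|^2\le C|\lambda|$, which bounds $|\lambda|$ independently of $\eps$.
\end{proof}

\end{document}
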